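\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cG{{\mathcal G}}
\def\cU{{\mathcal U}}
\def\m{{\mathfrak m}}
\def\tr{{\rm tr}}
\def\ra{\rightarrow}

\title[Zariski homeomorphisms]{Zariski homeomorphisms of real and $p$-adic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a normal real or $p$-adic variety of dimension $\ge 2$ with
Zariski dense rational points is determined, up to isomorphism of ground
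fields and biregular isomorphism, by the Zariski topology on its
set of rational points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sect:intro}

This paper is concerned with recovering a variety from its Zariski topology.
The model result is due to Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS}:
a normal projective variety of dimension $\ge 2$ over an uncountable field of
characteristic zero is determined by the underlying space of its scheme.
Over uncountable algebraically closed fields, Castle and O'Gorman extended
this to all quasi-projective varieties, up to normalization and inseparable
maps \cite{CO}. These theorems use all closed points. A real algebraic
variety in the sense of \cite{BCR} lives on a much smaller space, whose points
are the real points and whose closed sets are the real algebraic subsets.
Does this space determine the variety? Over a countable real closed field it
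remembers only the dimension (see the section on the real Zariski topology
in \cite{KLOS}). We prove that over $\R$ the answer is positive, and that the
same holds over $p$-adic fields.

\begin{defi}
A {\em Polish field} is a field of characteristic zero with a nontrivial
absolute value, for which it is complete and has a countable dense subset.
A {\em variety} over a field $k$ is an integral quasi-projective $k$-scheme $X$.
It is {\em full} if $X(k)$ is Zariski dense in $X$.
\end{defi}

Examples of Polish fields are $\R$, finite extensions of $\Q_p$, and
$F(\!(t)\!)$ for a countable field $F$ of characteristic zero.
Besides the Zariski topology, $X(k)$ carries the {\em strong} topology, defined
by the absolute value. Given an isomorphism of fields $\sigma: k\ra l$, we write
$X^\sigma$ for the base change of $X$ and $\sigma:X(k)\ra X^\sigma(l)$ for the
induced bijection.

\begin{theo}
\label{thm:general}
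Let $k$ and $l$ be Polish fields, not both algebraically closed. Let $X$ and
$Y$ be full varieties over $k$ and $l$, with projective closures
$\bar X$ and $\bar Y$, and assume that $\dim X\ge 2$. A bijection
$$
\Phi\,:\, X(k)\ra Y(l)
$$
is a homeomorphism for the Zariski topologies if and only if there exist an
isomorphism of fields $\sigma:k\ra l$ and a closed subvariety
$\Gamma\subset \bar X^\sigma\times \bar Y$ with the following property:
\begin{itemize}
\item[$(*)$] for every $x\in X(k)$, the point $(\sigma x,\Phi x)$ is the only
point of $\Gamma$ over $\sigma x$, and the only point of $\Gamma$ over $\Phi x$.
\end{itemize}
In this case $\Gamma$ is the graph of a birational map, and $\sigma$ and $\Phi$ are
homeomorphisms for the strong topologies.
\end{theo}

In $(*)$, all points of the scheme $\Gamma$ are taken into account, rational
or not. No continuity or measurability of $\Phi$ for the strong topology is
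assumed. For normal varieties, the conclusion takes a simpler form.

\begin{theo}
\label{thm:normal}
Keep the hypotheses of Theorem~\ref{thm:general}, and assume that $X$ and $Y$ are
normal at their rational points. Then every Zariski homeomorphism
$\Phi:X(k)\ra Y(l)$ is of the form $f\circ\sigma$, where $\sigma:k\ra l$ is an
isomorphism of fields and $f$ is an isomorphism from a Zariski open
neighborhood of $X^\sigma(l)$ in $X^\sigma$ onto a Zariski open neighborhood of
$Y(l)$ in $Y$.
\end{theo}

Since $\R$ has no nontrivial automorphisms, we obtain:

\begin{coro}
\label{coro:real}
Let $V$ and $W$ be irreducible nonsingular real algebraic sets, with
$\dim V\ge 2$. A bijection $V\ra W$ is a Zariski homeomorphism if and only if it
is a biregular isomorphism.
\end{coro}

Thus the sphere and the real projective plane are not Zariski homeomorphic.
More generally, by the theorem of Biswas and Huisman \cite{BH}, the real loci of
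two smooth projective rational real surfaces are Zariski homeomorphic exactly
when they are diffeomorphic. Likewise, the planes $\R^2$, $\C^2$ and $\Q_p^2$,
for all primes $p$, are pairwise non-homeomorphic in the Zariski topology.

\begin{rema}
The condition on the dimension is necessary: on a full curve, the Zariski
topology is the cofinite topology. We do not treat positive characteristic,
complete fields without a countable dense subset, or uncountable real closed
fields that are not Polish.
\end{rema}

\section{Background}
\label{sect:back}

The approach of \cite{KLOS} is to recover linear equivalence of divisors, and
that of \cite{CO} is to show that the images of hyperplane sections form a
definable family. Both start from the algebraicity of topological pencils.
This starting point is missing for rational points. Disjoint real curves may
meet in non-real points, so an infinite family of disjoint real curves of bounded
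degree need not lie in a one-parameter algebraic family. Moreover, Zariski
homeomorphisms are abundant and do not preserve degrees. The map
$$
(u,v)\mapsto (u,\,v+(1+u^2)^{-1})
$$
of $\R^2$ sends non-vertical lines to cubics, and by a theorem of Koll\'ar and
Mangolte \cite{KM}, the biregular automorphisms of the sphere $S^2$ are dense in
its diffeomorphism group.

We proceed as follows. Over a field that is not algebraically closed there are
algebraic sets of arbitrarily small diameter, and this forces $\Phi$ to be Borel
(Section~\ref{sect:borel}). To each one-dimensional subfield of $k$, relative to
a countable base, we then attach a subfield of $l$, a priori of infinite
transcendence degree. A category argument shows that these subfields are
generically independent (Section~\ref{sect:subfields}). Their differentials satisfy
a sum rule and a product rule, and the coefficient in the product rule is the
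isomorphism $\sigma$ (Section~\ref{sect:funct}). Finally, curves and divisors through
non-rational points give $(*)$ (Section~\ref{sect:proof}).

The technique of reading off a field isomorphism from functional equations
among one-dimensional subfields is used by Bogomolov and Tschinkel \cite{BT}.
Section~\ref{sect:funct} is an infinitesimal form of Hrushovski's group and field
configuration arguments, see \cite{EH}. The last step, from a generic statement
to a statement at every point, has counterparts in \cite{KLOS} and \cite{CO}.
We do not use theorems from these four works.

\medskip

The following facts are standard. Let $k$ be a Polish field. For every variety $V$,
the space $V(k)$ is Polish in the strong topology. The words {\em meager},
{\em Borel} and {\em analytic} refer to this topology.

\begin{enumerate}
\item[(F1)]
By the implicit function theorem, a smooth morphism of smooth varieties is, on
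$k$-points, locally a projection $U\times U'\ra U$, with $U'$ open in some $k^m$.
If $V$ is a smooth variety, the $k$-points of a proper closed subvariety are
nowhere dense in $V(k)$. Hence a variety is full if and only if it has a smooth
rational point, and it is then geometrically integral. By generic smoothness,
preimages of meager sets under dominant rational maps of smooth varieties are meager.

\item[(F2)]
Let $K\subset k$ be a dense subfield which is algebraically closed in $k$, and $Z$ a
full variety defined over $K$. Then $Z(K)$ is Zariski dense in $Z$. Indeed, a
$k$-point whose \'etale coordinates lie in $K$ is a $K$-point.

\item[(F3)]
A Borel set differs from an open set by a meager set. If $A\subset U\times U'$ has
this property, with $U,U'$ Polish, then $A$ is meager if and only if its fibers
$A_u$ are meager for a comeager set of $u$ (Kuratowski--Ulam, \cite[8.41]{Kec}).
Analytic sets are stable under countable unions, countable intersections, and
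Borel images and preimages. A map of Polish spaces with analytic graph is Borel;
in particular, the inverse of a Borel bijection is Borel \cite[14.4, 14.12]{Kec}.

\item[(F4)]
A field which is complete for two inequivalent nontrivial absolute values is
algebraically closed (F.~K.~Schmidt, \cite{Sch}).
\end{enumerate}

Let $\Phi:X(k)\ra Y(l)$ be a Zariski homeomorphism, with $k,l,X,Y$ as in
Theorem~\ref{thm:general}. The irreducible Zariski closed subsets of $X(k)$ are the
sets $Z(k)$, for full closed subvarieties $Z\subset X$. The Krull dimension of $Z(k)$ is
$\dim Z$, since a smooth rational point lies on a flag of subvarieties smooth at this
point. Thus $\Phi$ induces a dimension-preserving bijection $Z\mapsto \Phi_*Z$ on full
closed subvarieties, characterized by
$$
(\Phi_*Z)(l)=\Phi(Z(k)).
$$
Put $n:=\dim X=\dim Y\ge 2$. By symmetry, we may assume that $l$ is not
algebraically closed.

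In Sections~\ref{sect:borel}--\ref{sect:funct} we replace $X$ and $Y$ by dense open
subvarieties whose rational points correspond under $\Phi$. We choose them so that
$$
X\subset \A^N_k,\qquad Y\subset \A^M_l
$$
are smooth and locally closed, and each coordinate function $x_j:X\ra\A^1$ is smooth.

\section{Measurability}
\label{sect:borel}

Let $\|\cdot\|$ be the maximum norm on $l^M$, and $B(y,\epsilon)$ the closed ball of
radius $\epsilon$ around $y$.

\begin{lemm}
\label{lemm:small}
There is a countable family $\cS$ of Zariski closed subsets of $Y(l)$ with the
following property. For every subvariety $H\subset Y$ of positive dimension, every
smooth point $y\in H(l)$ and every $\epsilon>0$, some $S\in\cS$ meets $H(l)$ and is
contained in $B(y,\epsilon)$.
\end{lemm}

\begin{proof}
Let $l(\theta)/l$ be an extension of degree $g>1$, and put
$\nu_2(u,v):={\rm Norm}(u+v\theta)$. Since $l$ is complete, all norms on $l(\theta)$
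are equivalent, so that $|\nu_2(u,v)|$ is comparable to $\max(|u|,|v|)^g$. Setting
$\nu_{m+1}(u,v):=\nu_2(\nu_m(u),v^{\deg\nu_m})$, we obtain a form $\nu=\nu_M$, of some
degree $e$, and a constant $C$, with
\begin{equation}
\label{eqn:nu}
C^{-1}\|u\|^e\le |\nu(u)|\le C\|u\|^e,\qquad u\in l^M.
\end{equation}
Let $D$ be a countable dense subset of $l^M\times l$, and let $\cS$ consist of the sets
$$
S_{u,r}:=\{\,v\in Y(l)\mid \nu(v-u)=r\,\},\qquad (u,r)\in D.
$$
We may assume that $H$ is smooth. The function $v\mapsto\nu(v-u)$ is nonconstant on $H$
for $u=y$, as $y$ is then its only zero in the infinite set $H(l)$. So it is
nonconstant for general $u$, and
$$
\A^M\times H\ra \A^M\times\A^1,\qquad (u,v)\mapsto (u,\nu(v-u)),
$$
is dominant. By (F1), the image of any neighborhood of $(y,y)$ has nonempty interior.
Hence, for every $\delta>0$, there are $u\in B(y,\delta)$ and
$v\in H(l)\cap B(y,\delta)$ such that $(u,r)\in D$, where $r=\nu(v-u)$. The set
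$S_{u,r}$ contains $v$. By \eqref{eqn:nu}, it lies in $B(y,\epsilon)$ when $\delta$ is small.
\end{proof}

\begin{prop}
\label{prop:borel}
The maps $\Phi$ and $\Phi^{-1}$ are Borel.
\end{prop}

\begin{proof}
For $1\le j\le N$ and $t\in k$, put
$$
E_j(t):=\Phi\big(\{\,x\in X(k)\mid x_j=t\,\}\big).
$$
Since $x_j$ is smooth, this is a finite union of sets $H(l)$, with $H\subset Y$ full,
closed and of dimension $n-1\ge 1$. For $S\in\cS$, the set
$$
A_{j,S}:=\{\,t\in k\mid E_j(t)\cap S\neq\emptyset\,\}=x_j(\Phi^{-1}S)
$$
is analytic, because $\Phi^{-1}S$ is Zariski closed.

Let $E^\circ_j(t)$ be the set of $y\in Y(l)$ such that, for every rational $\epsilon>0$,
there is an $S\in\cS$ with $S\subset B(y,\epsilon)$ and $t\in A_{j,S}$. The condition
$S\subset B(y,\epsilon)$ is closed in $y$, so the relation $y\in E_j^\circ(t)$ is
analytic in $(t,y)$. We have $E_j^\circ(t)\subset E_j(t)$, as $E_j(t)$ is strongly
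closed in $Y(l)$. By Lemma~\ref{lemm:small}, $E_j^\circ(t)$ is Zariski dense in $E_j(t)$.

Consequently, a point $y\in Y(l)$ lies in $E_j(t)$ if and only if, for every $d$, there
are finitely many points $y_1,\dots,y_r\in E^\circ_j(t)$ such that each polynomial of
degree $\le d$ vanishing at $y_1,\dots,y_r$ vanishes at $y$. The last condition is an
equality of ranks of two matrices, and is Borel in $(y_1,\dots,y_r,y)$. Thus the
relation $y\in E_j(t)$ is analytic. Finally, $y=\Phi x$ if and only if
$y\in E_j(x_j)$ for all $j$. So the graph of $\Phi$ is analytic, and (F3) applies.
\end{proof}

In the next two sections, the roles of $\Phi$ and $\Phi^{-1}$ are symmetric.

\section{One-dimensional subfields}
\label{sect:subfields}

A subfield of $k$ or $l$ will be called {\em saturated} if it is algebraically closed
in $k$, resp. $l$. The {\em saturation} of a subfield is its relative algebraic
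closure. A subvariety is {\em defined over} a subfield $E$ if its ideal in the ambient
polynomial ring is generated by polynomials over $E$. There is a smallest such $E$, and
a subvariety with a Zariski dense set of $E$-points is defined over $E$. The rational
points common to two distinct full curves defined over $E$ are algebraic over $E$.

By a {\em test curve} we mean a locally closed curve $B\subset \A^1\times X^r$, for some
$r\ge 1$, which is \'etale over $\A^1$. It comes with the Borel map
$$
f_B: B(k)\ra l^{rM},\qquad (c,x^1,\dots,x^r)\mapsto(\Phi x^1,\dots,\Phi x^r).
$$
For each $B$, fix a countable base $\cU_B$ of nonempty open subsets of $B(k)$.
For $U\in\cU_B$, let $J(B,U)$ be the ideal of polynomials $Q$ over $l$ such that
$Q\circ f_B$ vanishes on a comeager subset of $U$.

We fix countable, dense, saturated subfields $k_0\subset k$ and $l_0\subset l$ such that
\begin{enumerate}
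\item[(a)] $X$ and $Y$ are defined over $k_0$ and $l_0$, and $\Phi(X(k_0))=Y(l_0)$;
\item[(b)] if $B$ is a test curve defined over $k_0$ and $U\in\cU_B$, then $J(B,U)$ is
generated by polynomials over $l_0$;
\item[(c)] the analog of (b) holds for $\Phi^{-1}$.
\end{enumerate}
Such fields exist. Starting from any pair of countable dense subfields, these
requirements call for adjoining only countably many elements. We adjoin them, repeat,
and take the union.

For $a,b,c\in k$, let $K_c$ and $K_{a,b}$ be the saturations of $k_0(c)$ and $k_0(a,b)$.
For a saturated field $K$ with $k_0\subset K\subset k$, let $L(K)\subset l$ be the
saturation of the field generated over $l_0$ by the coordinates of all points of
$\Phi(X(K))$. Put
$$
L_c:=L(K_c),\qquad L_{a,b}:=L(K_{a,b}).
$$
These fields are countable, and $L(k_0)=l_0$. We write $\tr(x/K)$ for the transcendence
degree of $K(x)$ over $K$. Unless specified otherwise, algebraic independence in $k$ is
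over $k_0$.

By (F2), if $Z\subset X$ is full, closed and defined over $K$, then $\Phi_*Z$ is defined
over $L(K)$. This applies to the $K$-locus of a point $x\in X(k)$, that is, the smallest
closed subvariety defined over $K$ containing $x$. Indeed, it is geometrically integral
because $K$ is saturated, and it is smooth at $x$. Therefore
\begin{equation}
\label{eqn:tr}
\tr(\Phi x/L(K))\le \tr(x/K),\qquad \tr(\Phi x/l_0)=\tr(x/k_0),
\end{equation}
where the equality follows by applying the inequality to $\Phi$ and to $\Phi^{-1}$.
For $c\notin k_0$, the set $K_c\setminus k_0$ contains a coset of $k_0$, and so is dense
in $k$. Using \'etale coordinates, we see that $X(K_c)\neq X(k_0)$. Hence $L_c\neq l_0$.

\begin{lemm}
\label{lemm:curve}
Let $a,b\in k$ be algebraically independent, $c\in K_{a,b}\setminus k_0$, and
$x,x'\in X(K_c)\setminus X(k_0)$. There is a full curve $C\subset X$ through $x$ and
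$x'$ which is defined over $K_c$ but not over $k_0$. It contains infinitely many points
$z\in X(K_{a,b})$ with $\tr(z/k_0)=2$.
\end{lemm}

\begin{proof}
Since $n\ge 2$, Bertini's theorem gives infinitely many geometrically integral curves
over $K_c$ through $x$ and $x'$ that are smooth at $x$. Only the $k_0$-locus of $x$ can
be defined over $k_0$. Let $C$ be any of the others. The set $K_{a,b}\setminus K_c$ is
dense in $k$, so a local coordinate on $C$ provides infinitely many points
$z\in C(K_{a,b})\setminus C(K_c)$. If such a point had $\tr(z/k_0)\le 1$, its
$k_0$-locus would be a curve different from $C$, and $z$ would be algebraic over $K_c$.
\end{proof}

\begin{lemm}
\label{lemm:dep}
If $a,b\in k$ are algebraically independent, then $L_{a,b}$ is algebraic over the
compositum $L_aL_b$.
\end{lemm}

\begin{proof}
Let $E$ be the saturation of $L_aL_b$, and $x\in X(K_{a,b})$. We show that
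$\Phi x\in Y(E)$. This is clear if $x\in X(k_0)$.

Suppose that $\tr(x/k_0)=2$. The loci of $x$ over $K_a$ and $K_b$ are curves $C_a$ and
$C_b$. They are distinct, since otherwise they would be defined over
$K_a\cap K_b=k_0$. So $\Phi x$ lies on two distinct curves $\Phi_*C_a$ and $\Phi_*C_b$
defined over $E$.

Suppose that $\tr(x/k_0)=1$, so that $x\in X(K_c)$ for some $c\in K_{a,b}$. Let $C_0$ be
the $k_0$-locus of $x$, and $C$ a curve through $x$ as in Lemma~\ref{lemm:curve}. By the
previous case, $\Phi_*C$ has infinitely many $E$-points, and so is defined over $E$.
Again $\Phi x$ lies on two distinct curves $\Phi_*C$ and $\Phi_*C_0$ defined over $E$.
\end{proof}

\begin{lemm}
\label{lemm:indep}
For a comeager set of $(c_1,\dots,c_m)\in k^m$, the fields $L_{c_1},\dots,L_{c_m}$ are
algebraically independent over $l_0$.
\end{lemm}

\begin{proof}
Let $B_1,\dots,B_m$ be test curves defined over $k_0$, and write $f_i=f_{B_i}$. For a
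polynomial $P$ over $l_0$, the Borel set
$$
Z_P:=\Big\{\,b\in \prod_i B_i(k)\ \Big|\ P(f_1(b_1),\dots,f_m(b_m))=0\,\Big\}
$$
differs from an open set $O_P$ by a meager set. Call $b$ {\em exceptional} if it lies in
some $Z_P\setminus O_P$, or if $Q(f_i(b_i))\ne 0$ for some $i$, some $U\in\cU_{B_i}$
containing $b_i$, and some $Q\in J(B_i,U)$ with coefficients in $l_0$. The exceptional
points form a meager set. Its image in $k^m$ is meager, since $\prod B_i(k)\ra k^m$ is a
local homeomorphism. Take $(c_1,\dots,c_m)$ outside these countably many images, with
all $c_i\notin k_0$.

For each $i$, choose finitely many points of $X(K_{c_i})$. Together with $c_i$, they form
a point $b_i$ of a test curve $B_i$ defined over $k_0$, namely an open part of the
$k_0$-locus of $b_i$. Put $y_i=f_i(b_i)$. It suffices to show that the fields $l_0(y_i)$
are algebraically independent over $l_0$.

Let $P(y_1,\dots,y_m)=0$, with $P$ over $l_0$. Since $b$ is not exceptional, it lies in a
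box $\prod U_i\subset O_P$, with $U_i\in\cU_{B_i}$. So $P\circ(f_1,\dots,f_m)$ vanishes on
a comeager subset of this box. By (F3), if functions $\varphi_j$ on $U$ are linearly
independent modulo functions with meager support, and $\sum_j\varphi_j(u)\psi_j(u')$
vanishes on a comeager subset of $U\times U'$, then each $\psi_j$ vanishes on a comeager
subset of $U'$. By induction on $m$, we conclude that $P$ lies in the ideal generated by
the $J(B_i,U_i)$. By (b), these ideals are generated by polynomials over $l_0$, and such
polynomials vanish at $y_i$, because $b$ is not exceptional. Thus every relation among
$y_1,\dots,y_m$ over $l_0$ follows from relations involving a single $y_i$.
\end{proof}

\begin{lemm}
\label{lemm:generic}
There are comeager subsets $\cG_m\subset k^m$, $m\ge 1$, such that for every
$a=(a_1,\dots,a_m)\in\cG_m$:
\begin{enumerate}
\item the $a_i$ are algebraically independent over $k_0$, and the fields $L_{a_i}$ are
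algebraically independent over $l_0$;
\item every algebraically independent $r$-tuple of elements of $k_0(a)$ lies in $\cG_r$;
\item $(a,t)\in\cG_{m+1}$ for a comeager set of $t\in k$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\cG^0_m$ be the set of tuples satisfying (1). Let $\cG_m^{i+1}$ be the set of tuples
in $\cG^i_m$ that satisfy (2) and (3) with $\cG^i$ in place of $\cG$. All these sets are
comeager, by Lemma~\ref{lemm:indep}, (F1) and (F3). Put $\cG_m=\bigcap_i\cG^i_m$.
\end{proof}

We call the tuples in $\cG_m$ {\em generic}.

\section{Functional equations}
\label{sect:funct}

Let $\Omega=\Omega^1_{l/l_0}$. For a field $E$ with $l_0\subset E\subset l$, let
$\Omega_E\subset\Omega$ be the $l$-span of $dE$. Since the characteristic is zero,
$$
\Omega_E=l\otimes_E\Omega^1_{E/l_0},\qquad \Omega/\Omega_E=\Omega^1_{l/E},
$$
and algebraic independence over $E$ is equivalent to linear independence of
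differentials modulo $\Omega_E$. For $c\in k\setminus k_0$ and $x\in X(k)$, put
$$
\Omega_c:=\Omega_{L_c},\qquad P_x:=\Omega_{l_0(\Phi x)}.
$$
By \eqref{eqn:tr}, $\dim P_x=\tr(x/k_0)$. The space $\Omega_c$ is nonzero, and is spanned
by the lines $P_x$, for $x\in X(K_c)\setminus X(k_0)$. At this stage it could be
infinite-dimensional. We have:
\begin{enumerate}
\item[(D1)] If $(c_1,\dots,c_m)$ is generic, then the sum of the $\Omega_{c_i}$ is direct.
\item[(D2)] If $a,b$ are algebraically independent, then
$\Omega_a+\Omega_b=\Omega_{L_{a,b}}$.
\item[(D3)] If $c\notin k_0$ is algebraic over $k_0(x)$, then $P_x\cap\Omega_c\neq 0$.
\end{enumerate}
The first two statements follow from Lemmas~\ref{lemm:generic} and \ref{lemm:dep}. For
(D3), note that $\tr(x/K_c)=\tr(x/k_0)-1$. By \eqref{eqn:tr}, the map
$P_x\ra\Omega/\Omega_c$ is therefore not injective.

Let $(a,b)$ be generic, and let $c\in k_0(a,b)$ lie in neither $K_a$ nor $K_b$. The pairs
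$(a,c)$ and $(b,c)$ are generic, and
$$
\Omega_a\oplus\Omega_b=\Omega_a\oplus\Omega_c=\Omega_b\oplus\Omega_c .
$$
Hence there is a unique $l$-linear isomorphism $T_c:\Omega_a\ra\Omega_b$ with
$$
\Omega_c=\{\,v-T_cv\mid v\in\Omega_a\,\}.
$$
These decompositions already hold in $\Omega^1_{E/l_0}$, for $E=L_{a,b}$, by
Lemma~\ref{lemm:dep}. So $T_c$ maps $E\cdot dL_a$ onto $E\cdot dL_b$. We put
$$
\tau_{a,b}:=T_{a-b}.
$$

\begin{lemm}
\label{lemm:scalar}
Each $T_c$ is a scalar multiple of $\tau_{a,b}$.
\end{lemm}

\begin{proof}
Put $T=\tau_{a,b}^{-1}T_c$. Let $z\in X(K_{a,b})$ be a point with $\tr(z/k_0)=2$. By (D3),
the plane $P_z$ meets $\Omega_a$ and $\Omega_b$ nontrivially, so that
$$
P_z=\ell_z\oplus\ell_z',\qquad \ell_z\subset\Omega_a,\quad \ell'_z\subset\Omega_b,
$$
with lines $\ell_z$ and $\ell_z'$. It also meets $\Omega_c$ and $\Omega_{a-b}$. Thus both
$T_c$ and $\tau_{a,b}$ map $\ell_z$ to $\ell'_z$, and $\ell_z$ is an eigenline of $T$.

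Let $x,x'\in X(K_a)\setminus X(k_0)$, and let $C$ be a curve over $K_a$ through $x$ and $x'$
as in Lemma~\ref{lemm:curve}. Let $F\subset L_a$ be the smallest field of definition of
$\Phi_*C$ containing $l_0$. The space $W:=\Omega_F\subset\Omega_a$ is finite-dimensional.
The point $\Phi x$ lies on $\Phi_*C$ and on a different curve, defined over $l_0$. So it
is algebraic over $F$, and $P_x\subset W$. Similarly, $P_{x'}\subset W$.

Consider the infinitely many points $z\in C(K_{a,b})$ with $\tr(z/k_0)=2$. For each of them
$\tr(\Phi z/F)\le 1$. Hence $P_z\cap W\neq 0$, that is, $\ell_z\subset W$. Since $W$ is
finite-dimensional, only finitely many eigenvalues of $T$ occur on these lines. Choose an
infinite set $\Sigma$ of points $z$ with the same eigenvalue $s$. The set $\Phi(\Sigma)$
is Zariski dense in $\Phi_*C$, so $F$ lies in the field generated over $l_0$ by the
coordinates of its points. Therefore $W\subset\sum_{z\in\Sigma}P_z$. Projecting to
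$\Omega_a$ along $\Omega_b$, we get $W\subset\sum_{z\in\Sigma}\ell_z$.

Thus $T$ acts by the same scalar $s$ on $P_x$ and $P_{x'}$. As $x$ and $x'$ were
arbitrary, and such lines span $\Omega_a$, the map $T$ is a scalar.
\end{proof}

We now use an auxiliary element $o$ to trivialize the spaces $\Omega_c$. Let
$(o,a_1,\dots,a_m)$ be generic, with $m\ge 2$, and fix a nonzero
$w\in\Omega^1_{L_o/l_0}\subset\Omega_o$. For $c\in k_0(a_1,\dots,a_m)\setminus k_0$, put
$$
w(c):=\tau_{o,c}\,w\ \in\ \Omega_c\setminus\{0\}.
$$
As $w$ varies, the forms $w(c)$ span $\Omega_c$.

\begin{lemm}
\label{lemm:sum}
For algebraically independent $c,c'\in k_0(a_1,\dots,a_m)$, we have
$\tau_{c,c'}w(c)=w(c')$ and
\begin{equation}
\label{eqn:sum}
w(c-c')=w(c)-w(c').
\end{equation}
\end{lemm}

\begin{proof}
Put $e=c-c'$. By definition, $w-w(c)\in\Omega_{o-c}$ and $w-w(c')\in\Omega_{o-c'}$.
By (D2), the form $w(c)-w(c')$ lies in both spaces
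$$
\Omega_{o-c}+\Omega_{o-c'}=\Omega_e+\Omega_{o-c},\qquad
\Omega_c+\Omega_{c'}=\Omega_e+\Omega_c.
$$
The triple $(e,o-c,c)$ is generic, so $w(c)-w(c')\in\Omega_e$. This is the first claim.
Next, the form $w-w(c)+w(c')$ lies in both spaces
$$
\Omega_{o-c}+\Omega_{c'}=\Omega_{o-e}+\Omega_{c'},\qquad
\Omega_o+\Omega_e=\Omega_{o-e}+\Omega_o.
$$
The triple $(o-e,c',o)$ is generic, so this form lies in $\Omega_{o-e}$. This means that
$w(c)-w(c')=\tau_{o,e}\,w$.
\end{proof}

Let a bar denote the image in $\Omega^1_{l/L_o}$, and let $d$ also denote the differential
of the de Rham complex of $l/L_o$.

\begin{lemm}
\label{lemm:closed}
The forms $\bar w(c)$ are closed.
\end{lemm}

\begin{proof}
The form $\bar w(c)$ comes from $\Omega^1_{E/L_o}$, where $E=L_{o,c}$ is algebraic over
$L_oL_c$. Hence $d\bar w(c)\in\wedge^2\bar\Omega_c$. Choose $c'$ algebraically independent
of $c$. By (D1), $\Omega_c\oplus\Omega_{c'}$ injects into $\Omega^1_{l/L_o}$.
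By \eqref{eqn:sum},
$$
d\bar w(c-c')=d\bar w(c)-d\bar w(c')
$$
in
$$
\wedge^2\bar\Omega_c\ \oplus\ (\bar\Omega_c\otimes\bar\Omega_{c'})\ \oplus\
\wedge^2\bar\Omega_{c'}.
$$
The left side lies in $\wedge^2\bar\Omega_{c-c'}$. So it equals $\wedge^2(1-\tau)(\xi)$, where
$\tau=\tau_{c,c'}$ and $\xi\in\wedge^2\bar\Omega_c$. Comparing the first components, we find
$\xi=d\bar w(c)$. The middle component of the left side is the image of $\xi$ under the
injective map
$$
v\wedge v'\mapsto v'\otimes\tau v-v\otimes\tau v'.
$$
The middle component of the right side is zero. Hence $\xi=0$.
\end{proof}

We turn to multiplication. Let $(a,b)$ be generic. Applying Lemma~\ref{lemm:scalar} to the
pair $(a,ab)$ and to the element $b\in k_0(a,ab)$, we obtain a scalar
$\alpha(a,b)\in l^*$ such that
$$
\tau_{a,ab}\,v\equiv\alpha(a,b)\,v\pmod{\Omega_b},\qquad v\in\Omega_a.
$$
The map $\tau_{a,ab}$ and the decomposition $\Omega_a\oplus\Omega_b$ are defined over
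$L_{a,b}$, so $\alpha(a,b)\in L_{a,b}$. If $(o,a,b)$ is generic, then
$w(ab)=\tau_{a,ab}w(a)=\tau_{b,ab}w(b)$, by Lemma~\ref{lemm:sum}. This gives
\begin{equation}
\label{eqn:prod}
w(ab)=\alpha(a,b)\,w(a)+\alpha(b,a)\,w(b).
\end{equation}

\begin{lemm}
\label{lemm:sigma}
There is an embedding of fields $\sigma:k\ra l$ such that $\alpha(a,b)=\sigma(b)$ for all
generic pairs $(a,b)$.
\end{lemm}

\begin{proof}
Let $(a,a',b)$ be generic, and extend it by an element $o$. Expand both sides of
$$
w((a-a')b)=w(ab)-w(a'b)
$$
using \eqref{eqn:sum} and \eqref{eqn:prod}. The forms $w(a),w(a'),w(b)$ are linearly
independent, and comparison of coefficients gives
$$
\alpha(a,b)=\alpha(a-a',b)=\alpha(a',b),\qquad
\alpha(b,a-a')=\alpha(b,a)-\alpha(b,a').
$$
Any two generic pairs $(a,b)$ and $(a',b)$ can be extended to generic triples by the same
element. So $\sigma_0(b):=\alpha(a,b)$ depends only on $b\in\cG_1$. For generic $(a,b)$ we have
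\begin{equation}
\label{eqn:hom}
\sigma_0(a-b)=\sigma_0(a)-\sigma_0(b),\qquad \sigma_0(ab)=\sigma_0(a)\sigma_0(b).
\end{equation}
The first identity has just been proved. For the second, take $(o,c,a,b)$ generic and
compare the coefficients of $w(c)$ in $w(c\cdot ab)=w(ca\cdot b)$.

It remains to extend $\sigma_0$. For $t\in k$, the function
$g_t(a):=\sigma_0(a+t)-\sigma_0(a)$ is defined on a comeager set. For a comeager set of pairs
$(a,a')$, both $(a,a')$ and $(a+t,a'+t)$ are generic, and then $g_t(a)=g_t(a')$, by
\eqref{eqn:hom}. By (F3), $g_t$ is constant on a comeager set. Let $\sigma(t)$ be this
constant. The map $\sigma$ is additive, since $g_{s+t}(a)=g_s(a+t)+g_t(a)$. If $t\in\cG_1$,
then $(a+t,a)$ is generic for a comeager set of $a$, so $\sigma(t)=\sigma_0(t)\neq 0$.

The biadditive function $\sigma(st)-\sigma(s)\sigma(t)$ vanishes on $\cG_2$. An additive
function vanishing on a comeager subset of $k$ is zero, because every element of $k$ is a
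difference of two elements of that subset. Applying this in each variable in turn, we see
that $\sigma$ is multiplicative.
\end{proof}

\begin{prop}
\label{prop:rank}
For every $c\in k\setminus k_0$, the element $\sigma(c)$ does not lie in $l_0$, and $L_c$ is
the saturation of $l_0(\sigma(c))$.
\end{prop}

\begin{proof}
First let $b\in\cG_1$ be such that $\sigma(b)\notin l_0$. Choose a generic tuple
$(o,a,a',b)$. By \eqref{eqn:prod},
$$
\bar w(ab)=\sigma(b)\,\bar w(a)+\sigma(a)\,\bar w(b).
$$
Differentiating and using Lemma~\ref{lemm:closed}, we find
$$
d\sigma(b)\wedge\bar w(a)+d\sigma(a)\wedge\bar w(b)=0\quad\text{in }\ \Omega^2_{l/L_o}.
$$
Thus $d\sigma(b)\wedge\bar w(a)\wedge\bar w(b)=0$, and the image of $d\sigma(b)$ in
$\Omega^1_{l/L_o}$ is a linear combination of $\bar w(a)$ and $\bar w(b)$. Since
$\sigma(b)\in L_{a,b}$, we have $d\sigma(b)\in\Omega_a\oplus\Omega_b$, and this space injects
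into $\Omega^1_{l/L_o}$. Therefore
$$
d\sigma(b)\in l\,w(a)+l\,w(b)\quad\text{in }\ \Omega.
$$
The same holds with $a'$ in place of $a$, so $d\sigma(b)\in l\,w(b)$. This is true for every
nonzero $w\in\Omega^1_{L_o/l_0}$, and $d\sigma(b)\ne 0$. Hence $\Omega_b=l\,d\sigma(b)$, and
$L_b$ is algebraic over $l_0(\sigma(b))$.

Now let $c\in k\setminus k_0$ be arbitrary. As $\sigma$ is injective, a comeager set of
$a\in k$ satisfies the following conditions: the previous case applies to $a$ and to $a+c$;
the element $a$ is transcendental over $k_0(c)$; and $\sigma(a)$ is transcendental over the
countable field $L_c(\sigma(c))$. By Lemma~\ref{lemm:dep}, applied to $a$ and $a+c$, the field
$L_c$ is algebraic over $l_0(\sigma(a),\sigma(c))$. By the last condition on $a$, it is
algebraic over $l_0(\sigma(c))$. Since $L_c$ is saturated and different from $l_0$, the
claim follows.
\end{proof}

\begin{prop}
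\label{prop:alg}
The embedding $\sigma$ is an isomorphism, and $\sigma(k_0)=l_0$. For every $x\in X(k)$, the
point $\Phi x$ is algebraic over $l_0(\sigma x)$.
\end{prop}

\begin{proof}
The same construction, applied to $\Phi^{-1}$, gives an embedding $\sigma':l\ra k$. Put
$\rho=\sigma'\sigma$. Let $c\in k\setminus k_0$ and $x\in X(K_c)\setminus X(k_0)$. By
Proposition~\ref{prop:rank}, $\Phi x$ is algebraic over $l_0(\sigma(c))$. By the same
proposition for $\Phi^{-1}$, the point $x$ is algebraic over $k_0(\rho(c))$. Hence
$K_{\rho(c)}=K_c$, and
$$
d\rho(c)=\lambda_c\,dc\quad\text{in }\ \Omega^1_{k/k_0},
$$
for some $\lambda_c\in k^*$. If $a$ and $b$ are algebraically independent, the additivity of
$\rho$ gives $\lambda_a=\lambda_{a+b}=\lambda_b$. So $\lambda_c$ does not depend on $c$.
The multiplicativity of $\rho$ now gives
$$
\rho(b)\,da+\rho(a)\,db=b\,da+a\,db.
$$
Thus $\rho$ is the identity on $k\setminus k_0$, and hence on $k$. It follows that $\sigma$ and
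$\sigma'$ are mutually inverse. They interchange $k\setminus k_0$ and $l\setminus l_0$, so
$\sigma(k_0)=l_0$.

Let $a_1,\dots,a_m$ be a transcendence basis of $k_0(x)/k_0$. By (D3) and
Proposition~\ref{prop:rank}, the $m$-dimensional space $P_x$ contains the linearly independent
forms $d\sigma(a_i)$. So it is spanned by them, and $\Phi x$ is algebraic over
$l_0(\sigma(a_1),\dots,\sigma(a_m))$.
\end{proof}

\section{Reconstruction}
\label{sect:proof}

It remains to control $\Phi$ at every rational point, including the singular ones. The
following lemma produces divisors through a prescribed closed point.

\begin{lemm}
\label{lemm:system}
Let $q:Z\ra\bar Y$ be a surjective morphism of geometrically integral projective varieties of
the same dimension $n\ge 2$, over a field of characteristic zero, with $Z$ smooth. Let $z\in Z$
be a closed point, and $y'=q(z)$. There is a space $\Lambda\subset H^0(\bar Y,\cO(m))$, for
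some $m$, whose only base point is $y'$, such that for general $s\in\Lambda$
$$
{\rm div}(q^*s)=F+\Delta_s,
$$
where $F$ is the fixed part, supported in $q^{-1}(y')$, and $\Delta_s$ is geometrically
irreducible and contains $z$.
\end{lemm}

\begin{proof}
Let $\m\subset\cO_{\bar Y,y'}$ be the maximal ideal. Infinitely many prime divisors pass through
$z$; choose one, $\Delta$, that is not contained in $q^{-1}(y')$. Choose a nonzero $h\in\m$
vanishing on $q(\Delta)$, and an integer $e>{\rm ord}_z(q^*h)$. Let $I$ be the sheaf of ideals
with cosupport $y'$ and stalk $(h)+\m^e$.

The ideal $I\cO_{Z,z}$ is not principal. Otherwise it would be generated by $q^*h$, or by $q^*g$
for some $g\in\m^e$. The first is impossible because $\m^e$ does not vanish on $\Delta$. The
second is impossible because ${\rm ord}_z(q^*g)\ge e$.

Take $\Lambda=H^0(\bar Y,I(m))$, with $m$ so large that $\Lambda$ generates $I(m)$ and defines a
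birational map. Since $I\cO_{Z,z}$ is not principal, $z$ is a base point of the moving part of
$q^*\Lambda$. This moving part defines a map with image of dimension $n\ge 2$. By Bertini's
theorem \cite[Th\'eor\`eme 6.3]{Jou}, its general member is geometrically irreducible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We return to the original varieties $X$ and $Y$, and write $X^\circ$ and $Y^\circ$ for the open
subvarieties used in Sections~\ref{sect:borel}--\ref{sect:funct}. Suppose that $\Phi$ is a
Zariski homeomorphism. By (F4), the isomorphism $\sigma$ of Proposition~\ref{prop:alg} is a
homeomorphism. We use it to identify $l$ with $k$.

\medskip

{\em Step 1.}
By Proposition~\ref{prop:alg}, for each $x\in X^\circ(k)$ the $k_0$-locus of $(x,\Phi x)$ has
dimension $\le n$. There are only countably many such loci. By Baire's theorem, one of them has a
closure $\Gamma\subset\bar X\times\bar Y$ for which the set
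$$
G:=\{\,x\in X^\circ(k)\mid (x,\Phi x)\in\Gamma\,\}
$$
is not meager. Then $G$ is Zariski dense in $X$, and hence $\Phi(G)$ is Zariski dense in $Y$. So
$\Gamma$ is geometrically integral of dimension $n$, and surjects onto both factors.

Let $Z\ra\Gamma$ be a projective resolution of singularities, with projections $p:Z\ra\bar X$ and
$q:Z\ra\bar Y$. Let $V\subset Z$ be a dense Zariski open subset which embeds in $\Gamma$ and is
\'etale over $X^\circ$ and over $Y^\circ$. Put
$$
R:=\{\,v\in V(k)\mid \Phi(p(v))=q(v)\,\}.
$$
This set is Borel, by Proposition~\ref{prop:borel}. It is not meager, since $p$ is a local
homeomorphism on $V(k)$ and $p(R)$ contains $G$ up to a nowhere dense set. Note that $R$ does not
change when $\Phi$ is replaced by $\Phi^{-1}$.

\medskip

{\em Step 2.}
We prove $(*)$. Let $x\in X(k)$, put $y=\Phi x$, and let $z\in Z$ be a closed point with
$p(z)=x$. Suppose that $y':=q(z)$ is different from $y$. Take $\Lambda$ as in
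Lemma~\ref{lemm:system}, viewed as an affine space. Put $V'=V\setminus q^{-1}(y')$ and
$$
\mathcal I:=\{\,(v,s)\in V'\times\Lambda\mid s(q(v))=0\,\}.
$$
This is a vector bundle over $V'$, so the preimage of $R$ in $\mathcal I(k)$ is Borel and not
meager. The projection $\mathcal I\ra\Lambda$ is dominant, with fibers $\Delta_s\cap V'$. Let
$\Lambda^\circ\subset\Lambda$ be a dense Zariski open subset over which this projection is smooth,
the conclusion of Lemma~\ref{lemm:system} holds, and $s(y)\neq 0$. By (F1) and (F3), there is an
$s\in\Lambda^\circ(k)$ such that $R\cap\Delta_s$ is not meager in $(\Delta_s\cap V')(k)$. Then
$R\cap\Delta_s$ is Zariski dense in $\Delta_s$.

Since $z\in\Delta_s$, the point $x$ lies in the Zariski closure of the set
$$
A:=p(R\cap\Delta_s)\subset X(k).
$$
The section $s$ vanishes on $\Phi(A)=q(R\cap\Delta_s)$. As $\Phi$ is Zariski continuous, $s$
vanishes at $y=\Phi x$, a contradiction.

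Hence the fiber of $\Gamma$ over $x$, which is nonempty, consists of the single point
$(x,\Phi x)$. The same argument for $\Phi^{-1}$ gives the other half of $(*)$.

\medskip

{\em Step 3.}
Conversely, let $\Phi$ be a bijection, and let $\sigma$ and $\Gamma$ satisfy $(*)$. By (F4), we may
again identify the two fields. Now write $p$ and $q$ for the projections of $\Gamma$. If
$H\subset\bar Y$ is closed, then $p(q^{-1}H)$ is closed, and by $(*)$ its intersection with $X(k)$
is $\Phi^{-1}(H\cap Y(k))$. So $\Phi$ is Zariski continuous, and so is its inverse.

The proper morphism $p$ has finite fibers over the dense set $X(k)$. It is therefore finite over a
neighborhood of $X(k)$, and finite \'etale over a dense open set. Over a rational point of the
latter, the fiber is a single rational point. Hence $p$ is birational, and similarly for $q$.

Finally, let $x\in X(k)$, and let $g$ be a function on $\bar Y$ which is regular and vanishes at
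$\Phi x$. By $(*)$, the finite $\cO_{X,x}$-algebra $(p_*\cO_\Gamma)_x$ is local, and $q^*g$ lies in
its maximal ideal. This ideal is the radical of the ideal generated by $\m_x$. So $q^*g$ satisfies
a monic equation whose other coefficients lie in $\m_x$. It follows that $g(\Phi x')\ra 0$ as
$x'\ra x$ in the strong topology. Applying this to affine coordinates centered at $\Phi x$, we see
that $\Phi$ is strongly continuous. The same holds for $\Phi^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
Identify $k$ with $l$ by $\sigma$, and let $p$ and $q$ be the projections of the variety $\Gamma$
of Theorem~\ref{thm:general}. The morphism $p$ is birational, and finite over a neighborhood of
each $x\in X(k)$. Since $X$ is normal at $x$, it is an isomorphism over an open set $X'\subset X$
containing $X(k)$. Likewise, $q$ is an isomorphism over an open set $Y'\subset Y$ containing
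$Y(k)$. The open set
$$
\Gamma':=p^{-1}(X')\cap q^{-1}(Y')
$$
contains the graph of $\Phi$, and $f=q\circ p^{-1}:p(\Gamma')\ra q(\Gamma')$ is the required
isomorphism.
\end{proof}

\end{document}
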